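# The variance of the number of nodal domains of a random wave is at least of the order of the area

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of nodal domains of a Gaussian spherical harmonic of degree $n$ has variance at least $cn^2$. For Berry's random plane wave in a disc of radius $T$, the variance is at least $cT^2$. This is the lower bound predicted by Bogomolny and Schmit. The best previous bound, due to Nazarov and Sodin, was $n^\sigma$ for a small unspecified $\sigma>0$.

## 1. Introduction

Let $\mathbb S\subset\mathbb R^3$ be the sphere of radius $n$ centred at the origin. Distances are Euclidean. The cap $B(p,r)=\{x\in\mathbb S:|x-p|<r\}$ has area $\pi r^2$ for $r\le 2n$.

Let $\mathcal H$ be the space of real homogeneous harmonic polynomials of degree $n$, with norm $\|h\|^2=\frac{2n+1}{4\pi n^2}\int_{\mathbb S}h^2$. Its reproducing kernel is $K_x(y)=K(x,y)=P_n(x\cdot y/n^2)$, where $P_n$ is the Legendre polynomial. The random spherical harmonic $f$ is the standard Gaussian vector in $\mathcal H$.

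Almost surely the zero set $Z(f)\subset\mathbb S$ is a union of disjoint smooth loops. Let $N(D)$ be the number of loops contained in $D$. The number of nodal domains is $N(\mathbb S)+1$. The local limit of $f$ is the *random plane wave*, the Gaussian field on $\mathbb R^2$ with covariance $J_0(|x-y|)$.

### Previous results

The percolation model of Bogomolny and Schmit [BS] predicts that the mean and the variance of $N(\mathbb S)$ both have order $n^2$. Nazarov and Sodin [NS1] proved this for the mean. In [NS2] they stated the variance prediction as $n^{2-\varepsilon}<\operatorname{Var}N(\mathbb S)<n^{2+\varepsilon}$, and proved
$$\operatorname{Var}N(\mathbb S)\ge n^\sigma\quad\text{for some }\sigma>0.$$
To my knowledge this lower bound has not been improved; see [M] for a recent account of the literature.

For the plane wave in a box of side $T$, Beliaev, McAuley and Muirhead proved the upper bound $CT^{7/2}$ [BMM2]. They also proved a lower bound $cT^3$ for component counts at certain nonzero levels [BMM1], by a method that excludes the nodal level.

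### New results

**Theorem 1.** There are absolute constants $c>0$ and $T_0$ such that, for $T_0\le T\le n$ and $o\in\mathbb S$,
$$\operatorname{Var}N(\mathbb S)\ge cn^2,\qquad \operatorname{Var}N(B(o,T))\ge cT^2.$$
For the random plane wave, the number of nodal domains contained in a disc of radius $T\ge T_0$ has variance at least $cT^2$.

This settles the lower half of the prediction with no loss in the exponent. The upper half is not addressed here. The proof uses a second new result.

**Theorem 2.** For $r\ge2$, the expected sum of the diameters of the loops of $Z(f)$ with diameter at least $r$ is at most $Cn^2e^{-c\sqrt{\log r}}$.

The nodal length alone gives only $Cn^2$.

### Method

Azaïs, Dalmao and Delmas [ADD] prove non-degeneracy for critical point counts without computing the lowest Wiener chaoses. They test instead against Hermite polynomials of high order in the value of the field. We apply this idea to the non-local functional $N$.

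As in [NS2], write $f=f_0+\alpha g$ with $f_0$ and $g$ independent. We test $N$ against
$$G=\sum_{p\in S}H_{11}(g(p)),$$
where $S$ is a set of almost singular zeros of $f_0$ and $H_j$ is the $j$th monic Hermite polynomial for the standard Gaussian measure.

In [NS2], $\alpha$ is close to $n^{-2}$, so that the relevant values of $g$ are nearly independent. We need $\alpha$ to be constant. Near independence is then impossible, since $S$ has about $\alpha n^2$ points while $\dim\mathcal H=2n+1$. The substitute is Proposition 6, which says that adaptive linear measurements of $g$ reveal little about $G$.

That proposition is in the spirit of the Schramm–Steif inequality [SS], and its last step is an elementary relative of the estimates of Frank and Sabin [FS]. Counting components by truncated exploration is as in [CRT]. Deriving tortuosity from the absence of straight runs goes back to [AB]. The perturbed grid in Section 5 follows [SW].

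## 2. Preliminaries

Throughout, $c$ and $C$ are positive absolute constants and $n$ is large. The domain $D$ is either $B(o,T)$ with $1\le T\le n$, or $\mathbb S$, in which case we set $T=n$. Write
$$d_*(x,y)=\min(|x-y|,|x+y|),\qquad |u|_1=|u|+|\nabla u|.$$

Let $\Pi_{p,k}=\Pi_{-p,k}$ be the orthogonal projection of $\mathcal H$ onto the modes of angular frequency $|m|\le k$ about the axis through $p$. It has rank at most $2k+1$, and is the identity for $k\ge n$.

**Local approximation.** Kellogg's inequality [K] states that a homogeneous polynomial $q$ of degree $m$ satisfies $\sup|\nabla q|\le m\sup|q|$ on the unit ball. Hence every iterated derivative of $h\in\mathcal H$ along unit vectors is bounded by $\|h\|$ on $\{|x|\le n\}$. In particular, by Sobolev embedding, $\|f\|_{C^2(B(p,1))}$ has bounded moments.

Let $h_{p,k}$ be the Taylor polynomial of $h$ of degree $k$ at $p$. For $x\in\mathbb S$,
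$$|\partial^\beta(h-h_{p,k})(x)|\le\|h\|\,\frac{|x-p|^{k+1-|\beta|}}{(k+1-|\beta|)!}.$$
A mode of frequency $m$ vanishes to order $|m|$ on the axis. So $h_{p,k}$ depends only on $\Pi_{p,k}h$, and $h-\Pi_{p,k}h$ obeys the same bound. Sobolev embedding on unit caps gives
$$\mathbb E\|f-f_{p,k}\|^2_{C^2(B(p,k/20))}+\mathbb E\|f-\Pi_{p,k}f\|^2_{C^2(B(p,k/20))}\le Ce^{-3k}.\tag{1}$$

**Decay of correlations.** For $k\ge1$,
$$\|\Pi_{x,k}\Pi_{y,k}\|^2\le Ck^3/d_*(x,y),\qquad K(x,y)^2\le C/d_*(x,y).\tag{2}$$
Indeed, up to phases, the matrix entries are the Wigner functions $d^n_{mm'}(\vartheta)$, where $\vartheta$ is the angle between $x$ and $y$. Their squares are $\frac2{2n+1}(1-z)^a(1+z)^bq(z)^2$. Here $z=\cos\vartheta$, $a=|m-m'|$, $b=|m+m'|$, and $q$ is an orthonormal Jacobi polynomial with parameters $a,b$. By [NEM],
$$(1-z)^{a+1/2}(1+z)^{b+1/2}q(z)^2\le \tfrac{2e}{\pi}\big(2+\sqrt{a^2+b^2}\big).$$
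Each squared entry is thus at most $Ck/(n\sin\vartheta)$, and (2) follows.

**The local limit.** A *chart* is an exponential map with a choice of orthonormal frame. In a chart, $f$ converges in law in $C^\infty_{\rm loc}$ to the random plane wave. The support of the latter contains every finite real combination of plane waves of wave number 1.

The values and gradients of the random plane wave at two distinct points form a non-degenerate Gaussian vector, because $e^{iy\cdot\xi}$, $y\ne0$, is not a rational function on the circle $|\xi|=1$. Combining this with (2), for each fixed $\delta>0$ and large $n$,
$$(f(x),\nabla f(x),f(y),\nabla f(y))\text{ has density at most }C_\delta\text{ when }d_*(x,y)\ge\delta.\tag{3}$$

**Size of the nodal set.** By the Faber–Krahn inequality, every nodal domain has area at least $c$. So $B(p,r)$ contains at most $Cr^2$ loops. With $\mathcal L$ denoting length, we also have
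$$\|\mathcal L(Z(f)\cap B(p,r))\|_4\le Cr^2\qquad(r\ge1).\tag{4}$$
To see this, restrict $f$ to a great circle parametrised by arclength. It becomes a stationary trigonometric polynomial with frequencies in $[-1,1]$, so $\mathbb E|f(z)|^2\le e^{2|\operatorname{Im}z|}$. Jensen's formula bounds its number of zeros in $[-2,2]$ by $C\log(\max_{|z|\le4}|f(z)|/|f(0)|)$, which has bounded moments. Crofton's formula and Minkowski's inequality give (4).

**Transversality.** Let $r\ge1$ and $0<\tau<1$. Outside an event of probability $Cr^2\tau^{1/2}$,
$$\|f\|_{C^2(B(p,r))}\le\tau^{-1},\qquad |f|_1\ge\tau\text{ on }B(p,r),\qquad |f|+|\partial_{\tan}f|\ge\tau\text{ on }\partial D\cap B(p,r).\tag{5}$$
Indeed, by Chebyshev's inequality we may assume $\|f\|_{C^2(B(p,r+1))}\le\tau^{-1/4}$. If the second condition fails, the set $\{|f|_1\le C\tau\}\cap B(p,r+1)$ has area at least $c\tau^{5/2}$. Its expected area is at most $Cr^2\tau^3$, so Markov's inequality applies. For the third condition, compare the lengths $c\tau^{5/4}$ and $Cr\tau^2$.

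**Lemma 3.** Let $u,v\in C^2(\mathbb S)$, with $|u|_1\ge\tau$ on $\operatorname{supp}v$ and $|v|_1\le\tau/2$. Put $u_s=u+sv$. The time-one flow $\Theta$ of
$$V_s=-\frac{v\,\nabla u_s}{u_s^2+|\nabla u_s|^2}\qquad(V_s=0\text{ off }\operatorname{supp}v)$$
satisfies $\operatorname{sign}(u+v)\circ\Theta=\operatorname{sign}u$. Moreover $|V_s|\le3\sup|v|/\tau$.

*Proof.* The denominator is at least $\tau^2/8$ on $\operatorname{supp}v$, so $V_s$ is $C^1$ and obeys the stated bound. Along a trajectory, $\frac d{ds}u_s=vu_s^2/(u_s^2+|\nabla u_s|^2)$. This is a bounded multiple of $u_s$, so the sign is preserved. ∎

For a regular zero set, let $\Phi_t$ be the unit-speed flow along it, with the positive side on the left. For $r\ge1$, a *$(p,r)$-functional* is a functional of one of two types.

- **(a)** $F(u)=\sum_\gamma\phi(\gamma)\mathbf 1_{\gamma\subset D}$, summed over the components of $Z(u)$. Here $\phi$ is a function of compact sets that vanishes unless $\gamma\subset B(p,r)$.
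- **(b)** $F(u)=\int_{Z(u)}\phi(x,\Phi_tx)\,d\mathcal L(x)$ with $0\le t\le r$. Here $\phi(x,y)$ is defined for $|x-y|\le t$ and vanishes unless $x\in B(p,r)$.

In both cases we require $|\phi|\le C$ and that $\phi$ be $C$-Lipschitz, using the Hausdorff distance in (a).

**Lemma 4.** Let $F$ be a $(p,r)$-functional. Let $u$ be a random $C^2$ function with $\|F(u)\|_4,\|F(f)\|_4\le A$ and $\mathbb P(\|u-f\|_{C^2(B(p,4r))}>\varepsilon)\le\varepsilon$. Then
$$\|F(u)-F(f)\|_2\le C(A+1)r^3\varepsilon^{1/80}.\tag{6}$$
Consequently $F^{(k)}:=\mathbb E[F(f)\mid\Pi_{p,k}f]$ satisfies
$$\|F(f)-F^{(k)}\|_2\le Ce^{-ck}\qquad(k\ge80r).\tag{7}$$

*Proof.* We may assume that $\varepsilon$ is small. Put $\tau=\varepsilon^{1/10}$. Work on the event where (5) and $\|u-f\|_{C^2}\le\varepsilon$ hold on $B(p,4r)$. By Hölder's inequality, the complement contributes at most $CAr^{1/2}\varepsilon^{1/80}$.

Apply Lemma 3 to $f$ and $\chi(u-f)$, where $\chi$ is a cutoff supported in $B(p,4r)$ and equal to 1 on $B(p,3r)$. Then $|V_s|\le C\tau^9$ and $|\nabla V_s|\le C\tau^7$. So $\Theta$ moves points by at most $C\tau^9$ and changes lengths by a factor $1+O(\tau^7)$.

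The map $\Theta$ also preserves $\mathbf 1_{\gamma\subset D}$ for the relevant loops. This is clear unless $\gamma$ comes within $C\tau^9$ of some $y\in\partial D$. In that case $|f(y)|\le C\tau^8$. By (5), the derivative of $f$ along circles centred at $o$ then has modulus at least $\tau/4$ on $B(y,c\tau^2)$. Since $|\nabla f|\le\tau^{-1}$, the distance to $o$ varies monotonically along $\gamma$ there, at rate at least $c\tau^2$. Thus $\gamma$ reaches distance $c\tau^4$ from $D$, and neither $\gamma$ nor $\Theta\gamma$ lies in $D$.

It follows that $|F(u)-F(f)|\le C\tau^7r\big(r^2+\mathcal L(Z(f)\cap B(p,4r))\big)$. With (4), this proves (6).

For (7), obtain $u$ from $f$ by resampling $(I-\Pi_{p,k})f$. Then $\|F(f)-F^{(k)}\|_2\le\|F(f)-F(u)\|_2$. By (1) we may take $\varepsilon=Ce^{-k}$, and $A=Cr^2$. ∎

## 3. Adaptive linear queries

Let $g$ be standard Gaussian in $\mathcal H$. An *exploration of depth $k$* observes at most $k$ linear functionals of $g$, each chosen as a function of the previous answers.

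By Gram–Schmidt we may assume that the answers are $\xi_j=\langle g,e_j\rangle$, where $e_j$ is zero or a unit vector orthogonal to its predecessors. Let $\mathcal F_j=\sigma(\xi_1,\dots,\xi_j)$, and let $P_j$ be the projection onto the span of $e_1,\dots,e_j$. Write $\mathcal F=\mathcal F_k$ and $P=P_k$. By induction, the law of $g$ given $\mathcal F_j$ is that of $P_jg+(I-P_j)g'$, with $g'$ an independent copy of $g$.

**Lemma 5.** If $F$ is a polynomial with $\mathbb EF(g)=0$, then
$$\mathbb E\big(\mathbb E[F\mid\mathcal F]\big)^2\le\mathbb E\big\|\mathbb E[\nabla F\mid\mathcal F]\big\|^2.$$

*Proof.* Put $M_j=\mathbb E[F\mid\mathcal F_j]$ and $V=\mathbb E[\nabla F\mid\mathcal F]$. Given $\mathcal F_{j-1}$,
$$M_j=\mathbb E_{g'}F\big(P_{j-1}g+\xi_je_j+(I-P_j)g'\big)$$
is a polynomial in $\xi_j$ with derivative $\mathbb E[\langle V,e_j\rangle\mid\mathcal F_j]$. The one-dimensional Gaussian Poincaré inequality and Jensen's inequality give $\mathbb E(M_j-M_{j-1})^2\le\mathbb E\langle V,e_j\rangle^2$. Sum over $j$ and use Bessel's inequality. ∎

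**Proposition 6.** Let $S\subset\mathbb S$ be $\Delta$-separated for $d_*$, with $\Delta\ge1$, and let $G=\sum_{x\in S}H_{11}(g(x))$. Let $X$ be determined by an exploration of depth $k$ for which $\max_{x\in S}\|PK_x\|\le\varepsilon$ surely. Then
$$|\mathbb E[XG]|\le C\varepsilon\,\big(\sqrt k+k/\Delta\big)\,\|X\|_2.$$
One may always take $\varepsilon=1$.

*Proof.* The derivatives of $G$ of order at most 4 have mean zero. Apply Lemma 5 five times, coordinate by coordinate. With $a_x=\mathbb E[H_6(g(x))\mid\mathcal F]$, this gives
$$\|\mathbb E[G\mid\mathcal F]\|_2^2\le C\,\mathbb E\sum_{x,y\in S}a_xa_yK(x,y)^5\le C\,\mathbb E\sum_{x\in S}a_x^2.$$
The last step uses $\sum_{y\in S}|K(x,y)|^5\le C$, which follows from (2).

Put $\mu_x=\sum_j\xi_je_j(x)$ and $\rho_x=\sum_je_j(x)^2=\|PK_x\|^2\le1$. Then
$$a_x=\mu_x^6-15\mu_x^4\rho_x+45\mu_x^2\rho_x^2-15\rho_x^3.$$
We can realise $\mu_x$ as a Brownian stochastic integral with quadratic variation $\rho_x$. The Burkholder–Davis–Gundy inequality gives $\mathbb E\mu_x^{12}\le C\mathbb E\rho_x^6$. Hence $\mathbb Ea_x^2\le C\mathbb E\rho_x^6\le C\varepsilon^2\mathbb E\rho_x^5$.

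It remains to bound $\sum_x\rho_x^5$. Let $E=\{x\in S:\rho_x\ge\lambda\}$. By separation, the $j$th nearest neighbour of a point of $E$ is at $d_*$-distance at least $c\Delta\sqrt j$. Using the Hilbert–Schmidt norm and (2),
$$\lambda^2|E|^2\le\Big(\operatorname{tr}P\sum_{x\in E}K_x\otimes K_x\Big)^2\le k\sum_{x,y\in E}K(x,y)^2\le Ck\big(|E|+|E|^{3/2}/\Delta\big).$$
Thus $|E|\le C\lambda^{-4}(k+k^2/\Delta^2)$. Integrating against $5\lambda^4d\lambda$ over $[0,1]$ gives $\sum_x\rho_x^5\le C(k+k^2/\Delta^2)$. Cauchy–Schwarz completes the proof. ∎

## 4. Long loops: proof of Theorem 2

**Lemma 7.** Let $1\le k\le\ell\le n/C$. For $p\in B(o,\ell)$, let $X_p$ be a function of $\Pi_{p,k}f$ with variance at most 1. Then the average of $X_p$ over $p\in B(o,\ell)$ has variance at most $Ck/\ell$.

*Proof.* Sogge's local estimate [S, (4.1)] reads, in our normalisation,
$$\int_{B(p,r)}h^2\le Cr\|h\|^2\qquad(h\in\mathcal H,\ r\ge1).\tag{8}$$

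Take a real unit-norm mode about $p$ of frequency $m\le k$. Write its squared $L^2$ mass within geodesic distance $s$ of $p$ as $\int_0^sw^2$, where $w$ is a multiple of $\sqrt{\sin(s/n)}$ times the radial profile. Legendre's equation becomes
$$w''+Qw=0,\qquad Q=\Big(1+\frac1{2n}\Big)^2-\frac{m^2-1/4}{n^2\sin^2(s/n)}.$$
On $[4k,\pi n/2]$, the function $Q$ is monotone with values in $[1/2,2]$. The energy $E=w'^2+Qw^2$ satisfies $|E'|\le|Q'|E/Q$, so it varies there by at most a factor 4. It is comparable to $\int w^2$ on each unit interval.

The hemisphere has mass of order $n$, and by (8) the interval $[0,4k]$ carries at most half of it. Hence $E\ge c$ and $\int_{4k}^{5k}w^2\ge ck$. Distinct modes are orthogonal on caps centred at $p$, so
$$\|\Pi_{p,k}h\|^2\le\frac Ck\int_{B(p,5k)}h^2.$$
Averaging over $p\in B(o,\ell)$ and using (8), we find that the average $\bar\Pi$ of the projections $\Pi_{p,k}$ has norm at most $Ck/\ell$.

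We may assume $\mathbb EX_p=0$. Let $Y$ be the average of the $X_p$, with chaos kernels $y_q\in\mathcal H^{\otimes q}$. Then
$$\|\mathbb E[Y\mid\Pi_{p,k}f]\|_2^2=\sum_{q\ge1}q!\,\|\Pi_{p,k}^{\otimes q}y_q\|^2\le\sum_{q\ge1}q!\,\langle y_q,(\Pi_{p,k}\otimes I)y_q\rangle.$$
The average of the right side is at most $\|\bar\Pi\|\|Y\|_2^2$. Since $\|Y\|_2^2$ is the average of $\mathbb E\big[X_p\,\mathbb E[Y\mid\Pi_{p,k}f]\big]$, we get $\|Y\|_2^2\le\|\bar\Pi\|^{1/2}\|Y\|_2$. ∎

Define a measure on pairs $(f,x)$ with $x\in Z(f)$ by
$$\mathbf EX=\frac1{4\pi n^2}\,\mathbb E\int_{Z(f)}X\,d\mathcal L.$$
It has bounded mass and is invariant under $\Phi_t$. Put
$$v_t(x)=(\Phi_tx-x)/t\in\mathbb R^3,\qquad\psi(t)=\mathbf E|v_t|^2.$$
Note that $|v_t|\le1$.

**Proposition 8.** If $M$ is a large integer, $t\ge M$ and $Mt\le n$, then
$$\psi(Mt)\le(1-c)\psi(t)+CM^{-1/8}.$$

*Proof.* **Step 1: straight points.** Let $U$ be the unitary operator of composition with $\Phi_t$, and let $A=\frac1M\sum_{j=0}^{M-1}U^j$. Put $v=v_t$ and $w=A^*Av$. Then $Av=v_{Mt}$, and $|Uw-w|\le2/M$ pointwise. Since $0\le I-A^*A\le I$,
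$$\mathbf E|v-w|^2\le\langle v,(I-A^*A)v\rangle=\psi(t)-\psi(Mt)=:\delta.$$
Let $b$ be the supremum of all forward and backward ergodic averages of $|v-w|$ under $U$. The $L^2$ maximal ergodic theorem gives $\mathbf Eb^2\le C\delta$.

We have $|U^jv-v|\le U^j|v-w|+|v-w|+2|j|/M$. Summing over $j$ gives
$$|\Phi_sx-x-sv(x)|\le|s|\big(2b(x)+2M^{-1/2}\big)+2t\qquad(|s|\le M^{1/2}t).\tag{9}$$
Call $x$ *straight* if $|v(x)|\ge M^{-1/8}$ and $b(x)\le|v(x)|/1000$.

**Step 2: nodal lines do not cross.** Put $\ell=M^{1/4}t$ and $\Sigma=M^{3/8}t$. Let $u_1,u_2$ be orthonormal tangent vectors at $o$. Suppose $x\in B(o,2\ell)$ is straight and $v/|v|$ is within $1/10$ of $u_i$. By (9), for $|\sigma|\le\Sigma$,
$$|\Phi_{\sigma/|v|}x-o-\sigma u_i|\le\Sigma/100+2t+2\ell+\Sigma/10\le\Sigma/8.$$

Such points cannot exist for both $i=1$ and $i=2$. Otherwise, project the two orbit segments to the tangent plane at $o$. The projection is injective on $B(o,2\Sigma)$, and the images cross a horizontal and a vertical strip. So the segments intersect, and neither contains an endpoint of the other. But following the flow from a common point until one segment ends produces an endpoint lying on both.

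**Step 3: both directions occur.** Put
$$\phi_i(v)=|v|\,\big(|v|/10-|v-|v|u_i|\big)_+,\qquad \zeta_p(x)=\frac3{\pi t^2}\big(1-|x-p|/t\big)_+.$$
Let $\beta$ be the average of $\zeta_p$ over $p\in B(o,\ell)$. It is a probability density supported in $B(o,2\ell)$. Define
$$Y_i=\int_{Z(f)}\phi_i(v)\,\beta\,d\mathcal L.$$
By Step 2, for at least one $i$ only non-straight points contribute to $Y_i$. At such points $\phi_i(v)\le|v|^2\le M^{-1/4}+10^6b^2$. By rotation invariance,
$$\mathbb E\min(Y_1,Y_2)\le C(M^{-1/4}+\delta).$$

Under $\mathbf E$, given $x$ and $|v|>0$, the direction $v/|v|$ is uniform on a circle. For $x\in B(o,2\ell)$, this circle is within $C\ell/n\le CM^{-3/4}$ of the unit circle spanned by $u_1,u_2$. Hence $\mathbb EY_i\ge c\psi(t)$.

Finally, $t^2\int_{Z(f)}\phi_i(v)\zeta_p\,d\mathcal L$ is a $(p,t)$-functional with $L^2$ norm at most $Ct^2$. Apply (7) and Lemma 7 with $k=\lceil80t\rceil$. The standard deviation of $Y_i$ is at most $C(t/\ell)^{1/2}+Ce^{-ct}\le CM^{-1/8}$.

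These three estimates give $c\psi(t)\le C\delta+CM^{-1/8}$, which is the claim. ∎

*Proof of Theorem 2.* By (4), we may assume that $r$ is large, and clearly that $r\le2n$. Take $M=\lfloor e^{\sqrt{\log r}}\rfloor$, $j=\lfloor\frac12\sqrt{\log r}\rfloor$ and $t=M^j\le\sqrt r$. Iterating Proposition 8 gives
$$\psi(t)\le C(1-c)^{j-1}+CM^{-1/8}\le Ce^{-c\sqrt{\log r}}.$$

Parametrise a loop $\gamma$ periodically by arclength. The curve $s\mapsto t^{-1}\int_0^t\gamma(s+u)\,du$ stays within $t$ of $\gamma(s)$ and has velocity $v_t(\gamma(s))$. So $\operatorname{diam}\gamma\le2t+\int_\gamma|v_t|\,d\mathcal L$. If $\operatorname{diam}\gamma\ge r\ge4t$, then $\operatorname{diam}\gamma\le2\int_\gamma|v_t|\,d\mathcal L$. The expected sum of these diameters is therefore at most $Cn^2\mathbf E|v_t|\le Cn^2\psi(t)^{1/2}$. ∎

## 5. The test variable

### 5.1 A figure eight

For $y\in\mathbb R^2$, put $(s,t)=y/\sqrt2$ and
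$$\varphi=\sin s\sin t+\varepsilon_0\varphi_1,\qquad\varphi_1=\cos s\cos t-\cos(\sqrt2s)+4\sin(s/5)\sin(7t/5).$$
This is a combination of plane waves of wave number 1. The function $\varphi_1$ and its gradient vanish at $0$. At $(s,t)=(\pm\pi,0)$, $(0,\pm\pi)$ and $\pm(\pi,\pi)$, its values are approximately $-0.73$, $-2$ and $-0.97$.

Fix a small $\varepsilon_0>0$. The squares $(0,\pi)^2$ and $(-\pi,0)^2$ become two positive lobes of $\varphi$. They touch at a non-degenerate saddle at $0$, and are cut off from their neighbours at the other six corners. Their boundary is a figure-eight component of $Z(\varphi)$, regular away from $0$. Fix a smooth neighbourhood $\Omega\subset\{|y|<9\}$ of the closed lobes such that $\varphi<0$ on the rest of $\overline\Omega$.

Say that $u$ is *$\eta$-close* if $\|u-\varphi\|_{C^2(\{|y|\le10\})}\le\eta$. By the inverse function theorem and Morse theory, we can fix $\kappa\in(0,1/20)$ and $\eta>0$ such that $\{|y|\le20\kappa\}\subset\Omega$ and every $\eta$-close $u$ has the following properties.

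- **(M1)** $u<0$ on $\partial\Omega$.
- **(M2)** $u$ has a non-degenerate critical point $z$ with $|z|\le\kappa/2$, and $|y-z|\le C|\nabla u(y)|$ for $|y|\le3\kappa$.
- **(M3)** $Z(u)\cap\Omega$ has one component if $u(z)>0$, and two if $u(z)<0$.

Since $H_{10}(0)=-945$, we can also fix $a\in(0,1)$ such that $H_{10}\le-1$ on $[-a,a]$.

### 5.2 Parameters

Let $\alpha>0$ be a small constant, to be fixed at the end. Put
$$L=\lceil\log^4(1/\alpha)\rceil,\qquad R=e^{\log^3(1/\alpha)},\qquad\tau=\alpha L^2,\qquad\Delta=\alpha^{-1/4}.$$
Assume $n\ge T\ge R^2$. The constants $c,C$ do not depend on $\alpha$. We write $A\lesssim B$ for $A\le CL^CB$. The notation $o(\cdot)$ refers to $\alpha\to0$, uniformly in $n$ and $T$.

Write $f=f_0+\alpha g$, where $f_0/\sqrt{1-\alpha^2}$ and $g$ are independent standard Gaussians in $\mathcal H$. Let $\mathbb E_g$ denote expectation given $f_0$. All choices below are made measurably in terms of $f_0$.

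### 5.3 Piecewise polynomial approximations

Let $\chi_\nu$, $\nu\in\kappa\mathbb Z^3$, be the tensor-product cubic B-splines. They form a $C^2$ partition of unity. Each is supported on $\nu+[-2\kappa,2\kappa]^3$ and is a polynomial of degree at most 9 on each lattice cube. We consider only those $\nu$ for which the support meets $\mathbb S$. A *cube* means a closed lattice cube meeting $\mathbb S$.

Let $\mathcal T_ph=h_{p,L}$ if $|\partial^\beta h(p)|\le L$ for all $|\beta|\le L$, and let $\mathcal T_ph=0$ otherwise. This polynomial depends only on $\Pi_{p,L}h$. Its $C^2$ norm within distance 1 of $p$ is at most $CL$. With $\bar\nu=n\nu/|\nu|$, define
$$\hat f_0=\sum_\nu\chi_\nu\mathcal T_{\bar\nu}f_0,\qquad W=\{x\in\mathbb S:|\hat f_0|_1(x)\le\tau\}.$$

The set $W$ is symmetric under $x\mapsto-x$. Choose a maximal symmetric $\kappa$-separated subset of $W$, and call its points *centres*. A centre is *isolated* if no other centre lies within distance $\Delta$.

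Call $\nu$ *active* if $\operatorname{supp}\chi_\nu$ meets $W$. For active $\nu$, choose a centre $p(\nu)$ within $\kappa$ of $W\cap\operatorname{supp}\chi_\nu$, with $p(-\nu)=-p(\nu)$. For other $\nu$, put $p(\nu)=\bar\nu$. In both cases $\operatorname{supp}\chi_\nu$ lies within $8\kappa$ of $p(\nu)$.

A cube *uses* the centre $p$ if it lies in $\operatorname{supp}\chi_\nu$ for some active $\nu$ with $p(\nu)=p$. It is *active* if it uses some centre. Each cube uses at most $C$ centres, and each centre is used by at most $C$ cubes. Define
$$\hat f=\hat f_0+\alpha\sum_\nu\chi_\nu\mathcal T_{p(\nu)}g,\qquad\tilde f=\hat f_0+\alpha\sum_{\nu\text{ active}}\chi_\nu\mathcal T_{p(\nu)}g.$$
Both functions have the parity of $n$, and both are surely within $C\alpha L$ of $\hat f_0$ in $C^2$. We need three further properties.

**Approximation.** By (1) and the Gaussian tail bound, on any given unit cap,
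$$\|\hat f_0-f_0\|_{C^2}+\|\hat f-f\|_{C^2}\le Ce^{-L}\quad\text{with probability at least }1-Ce^{-L}.\tag{10}$$

**Isotopy.** The support of $\hat f-\tilde f$ avoids $W$, so $|\tilde f|_1\ge\tau/2$ on it. Lemma 3 gives a homeomorphism $\Theta$ carrying $Z(\tilde f)$ onto $Z(\hat f)$. Its trajectories have length at most $C/L\le\kappa$. Given $f_0$, its restriction to a cube is therefore determined by the $\mathcal T_{p(\nu)}g$ with $\nu$ within distance 1 of that cube.

**Complexity.** A subset of $\mathbb R^3$ defined by boundedly many polynomial equations and weak inequalities of degree at most $d$ has at most $Cd^3$ components [Mi]. So the intersection of $Z(\tilde f)$ or $Z(\hat f)$ with a cube has at most $CL^3$ components. We call these *pieces*.

### 5.4 Good centres

Call a centre $p\in B(o,T/2)$ *good* if:

- it is isolated;
- $|\hat f_0(p)|\le a\alpha$;
- $\hat f_0$ is $\eta/2$-close in some chart centred within $2\kappa$ of $p$.

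For a good centre, let $\Omega_p$ be the image of $\Omega$ in such a chart. Let $S$ be the set of good centres. It is $\Delta$-separated for $d_*$.

**Lemma 9.** The expected number of centres in $B(o,3T)$ is $\lesssim\alpha T^2$. The expected number of non-isolated ones is $\lesssim\alpha^{3/2}T^2$. Moreover $\mathbb E|S|\ge c\alpha T^2$.

*Proof.* Since $\|\hat f_0\|_{C^2}\le CL$, the disjoint caps $B(p,\alpha)$ about the centres lie in $W'=\{|\hat f_0|_1\le2\tau\}$. By (10), $\mathbb P(x\in W')\le C\tau^3$. This bounds the first expectation by $C\alpha^{-2}\tau^3T^2$.

By (3) and (10), $\mathbb P(x,y\in W')\le C\tau^6$ when $\kappa/2\le|x-y|\le2\Delta$. This bounds the second expectation by $C\alpha^{-4}\tau^6\Delta^2T^2$.

For the last claim, fix a chart at $x\in B(o,T/4)$. Write $f_0=\sqrt{1-\alpha^2}(\xi K_x+f^\perp)$, where $f^\perp(x)=0$ and $\xi$ is an independent standard Gaussian. Fix a sufficiently small $\eta'>0$. By the local limit and $\varphi(0)=0$, the field $f^\perp$ is $\eta'$-close with probability at least $c$.

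On this event, $f_0$ is $\eta/4$-close for all $|\xi|\le C\eta'$. Let $z$ be its critical point from (M2). The critical value $f_0(z)$ is $O(\eta')$ at $\xi=0$, and its derivative in $\xi$ is $\sqrt{1-\alpha^2}K_x(z)\in[1/2,1]$. So, with probability at least $c\alpha$, the field $f_0$ is $\eta/4$-close and $|f_0(z)|\le a\alpha/2$. Since $e^{-L}=o(\alpha)$, we may also require the bound in (10) throughout the chart.

Then $z\in W$, so some centre $p$ lies within $\kappa$ of $z$. By (M2), $|p-z|\le C\tau$. Hence $|\hat f_0(p)|\le a\alpha/2+C\tau^2\le a\alpha$, and $p$ is good if it is isolated. Sum over $cT^2$ points $x$ at mutual distance at least 1, and subtract the non-isolated centres. ∎

Define $G=\sum_{p\in S}H_{11}(g(p))$. Then $\mathbb E_gG=0$, and by (2),
$$\mathbb EG^2=11!\,\mathbb E\sum_{p,p'\in S}K(p,p')^{11}\le C\,\mathbb E|S|.\tag{11}$$

## 6. Proof of Theorem 1

We will show that
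$$\mathbb E[N(D)\,G]\ge c\,\mathbb E|S|-o(\alpha)T^2.\tag{12}$$
Proposition 6 is always applied conditionally on $f_0$.

Let $\omega(s)=\min(1,(2-s)_+)$. For a compact set $\gamma$ and a function $u$, put
$$\theta(\gamma)=\omega(\operatorname{diam}\gamma/R)\,\mathbf 1_{\gamma\subset D},\qquad N_R(u)=\sum_\gamma\theta(\gamma),$$
where the sum is over the components of $Z(u)$. Steps 1–3 replace $N(D)$ by $N_R(\tilde f)$. Step 4 finds the main term, and Step 5 bounds the rest.

### Step 1. Removing long loops

Let $F$ be a $(p,r)$-functional. Given $f_0$, the variable $F^{(k)}$ is determined by $2k+1$ queries. Take $k=\lceil80r\rceil$. Apply Proposition 6 to $F^{(k)}$ and to the differences $F^{(2^{j+1}k)}-F^{(2^jk)}$. By (7),
$$\big|\mathbb E[(F(f)-F^{(k)})G]\big|\le Ce^{-cr},\qquad|\mathbb E[F(f)G]|\le Cr\|F(f)\|_2+Ce^{-cr}.\tag{13}$$

For $r\le2n$, define
$$w_{r,p}(\gamma)=\frac{r^2\,(1-\operatorname{dist}(p,\gamma)/r)_+}{\int_{\mathbb S}(1-\operatorname{dist}(p',\gamma)/r)_+\,dp'}.$$
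Its integral over $p$ is $r^2$. The denominator is at least $\pi r^2/3$, so $w_{r,p}$ is bounded and $C/r$-Lipschitz on sets of diameter at most $5r$. We have
$$N(D)-N_R(f)=\sum_{r=2^jR\le2T}r^{-2}\int F_{r,p}\,dp,$$
where $j\ge0$ and
$$F_{r,p}=\sum_{\gamma\subset D}w_{r,p}(\gamma)\Big[\omega\Big(\frac{\operatorname{diam}\gamma}{2r}\Big)-\omega\Big(\frac{\operatorname{diam}\gamma}r\Big)\Big].$$

This is a nonnegative $(p,5r)$-functional. It counts only loops of diameter at least $r$, and it vanishes unless $p\in B(o,3T)$. By (4), $\|F_{r,p}\|_3\le Cr$. Dropping the condition $\gamma\subset D$ and using rotation invariance, Theorem 2 gives $\|F_{r,p}\|_1\le Cre^{-c\sqrt{\log r}}$. By interpolation the same bound holds for $\|F_{r,p}\|_2$, with a smaller $c$. Now (13) gives
$$|\mathbb E[(N(D)-N_R(f))G]|\le CT^2\sum_{j\ge0}e^{-c\sqrt{\log(2^jR)}}=o(\alpha)T^2.$$

### Step 2. Replacing $f$ by $\hat f$

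Write $N_R(u)=R^{-2}\int F_p(u)\,dp$, where $F_p(u)=\sum_\gamma w_{R,p}(\gamma)\theta(\gamma)$ is a $(p,5R)$-functional. We have $F_p(\hat f)\le CR^2L^3$. By (10), we can apply (6) with $\varepsilon=CR^2e^{-L}$. Since $\log R=o(L)$, this gives $\|F_p(f)-F_p(\hat f)\|_2\le Ce^{-cL}$.

Take $k=\lceil400R\rceil$. The variable $F_p^{(k)}-F_p(\hat f)$ has $L^2$ norm at most $Ce^{-cL}$, and it is determined by $\lesssim R^2$ queries. Proposition 6 and the first part of (13) give $|\mathbb E[(F_p(f)-F_p(\hat f))G]|\le Ce^{-cL}$. Integrating over $p\in B(o,3T)$,
$$|\mathbb E[(N_R(f)-N_R(\hat f))G]|=o(\alpha)T^2.$$

### Step 3. Replacing $\hat f$ by $\tilde f$

From now on, $\gamma$ denotes a component of $Z(\tilde f)$. Let $\#\gamma$ be the number of cubes it meets, and $|\gamma|$ the number of active cubes it meets.

**Tracing.** To *open* an active cube is to query $\Pi_{p,L}g$ for the centres $p$ that it uses. This takes at most $CL$ queries and determines $\tilde f$ on the cube. On the other cubes, $\tilde f=\hat f_0$ is already known.

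Fix a root cube $Q$ and an integer $m$, and open $Q$ if it is active. Starting from a piece in $Q$, repeatedly add all pieces that meet the current union, opening cubes as the union reaches them. Abandon the trace if the union meets more than $m$ active cubes. Otherwise the trace ends with a whole component. Do this for each of the at most $CL^3$ pieces in $Q$.

This exploration has depth $\lesssim m$, and it finds all components that meet $Q$ and have $|\gamma|\le m$. For those with $\#\gamma\le m$, a further $\lesssim m$ queries determine $\Theta\gamma$.

**The comparison.** We have
$$N_R(\hat f)-N_R(\tilde f)=\sum_Q\sum_{m\text{ dyadic}}X_{Q,m},\qquad X_{Q,m}=\sum_{\substack{\gamma\cap Q\ne\emptyset\\ m/2<\#\gamma\le m}}\frac{\theta(\Theta\gamma)-\theta(\gamma)}{\#\gamma}.$$
Only components of diameter at most $2R+1$ contribute. So $m\le CR^2$, and there are $\lesssim1$ values of $m$. At most $CT^2$ cubes contribute.

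The numerator has modulus at most $C/R$, unless $Q$ is among the at most $CRT$ cubes within distance $3R$ of $\partial D$. For those cubes its modulus is at most 1. By Proposition 6, $|\mathbb E_g[X_{Q,m}G]|\lesssim1/R$ in the first case and $\lesssim1$ in the second. Since $T\ge R^2$,
$$|\mathbb E[(N_R(\hat f)-N_R(\tilde f))G]|\lesssim T^2/R+RT\le 2T^2/R.$$
This error is $o(\alpha)T^2$.

### Step 4. The main term

Let $p\in S$. The function $\tilde f$ is $\eta$-close in the chart of $p$. By (M1), every component lies inside or outside $\Omega_p$. Let $n_p$ be the number inside. These components have $\theta=1$. Since $p$ is isolated, $n_p$ is determined by $\Pi_{p,L}g$. Also $n_p\lesssim1$.

Let $z$ be the saddle of $\tilde f$ given by (M2). Since $|\nabla\tilde f(p)|\le2\tau$, we have $|p-z|\le C\tau$. Every $\nu$ with $\chi_\nu(p)\ne0$ is active and has $p(\nu)=p$. So, unless $\mathcal T_pg$ is truncated,
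$$\tilde f(z)=\tilde f(p)+O(\tau^2)=\hat f_0(p)+\alpha g(p)+O(\tau^2).$$

Put $t_p=-\hat f_0(p)/\alpha\in[-a,a]$. By (M3), $n_p=1+\mathbf 1_{g(p)<t_p}$ outside an event of conditional probability at most $C\tau^2/\alpha+Ce^{-L}\lesssim\alpha$. The difference between the two sides is determined by $2L+1$ queries. By Proposition 6, its conditional covariance with $G$ has modulus $\lesssim\alpha^{1/2}$. On the other hand,
$$\mathbb E_g\big[\mathbf 1_{g(p)<t_p}G\big]=-H_{10}(t_p)\frac{e^{-t_p^2/2}}{\sqrt{2\pi}}\sum_{p'\in S}K(p,p')^{11}\ge c\big(1-C\Delta^{-11/2}\big).$$
Hence $\mathbb E_g[n_pG]\ge c$ for small $\alpha$.

If $D=\mathbb S$, the set $-\Omega_p$ contributes the same count $n_p$. If $D$ is a cap, it contributes nothing. So the components inside the sets $\pm\Omega_p$ contribute at least $c\,\mathbb E|S|$ to $\mathbb E[N_R(\tilde f)G]$.

### Step 5. The other components

Consider the components outside all the sets $\pm\Omega_p$. None of them meets a cube using a centre in $\pm S$, because such a cube meets $\mathbb S$ only inside the corresponding set $\pm\Omega_p$.

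Call a cube *crowded* if it uses a non-isolated centre. Let $m_0$ be a power of 2 comparable to $\alpha^{-1/100}$. We split the components into four classes and bound the contribution of each to $\mathbb E[N_R(\tilde f)G]$. Only root cubes meeting $D$ are needed, and Lemma 9 bounds the expected numbers of active and crowded ones.

**Class 0: $|\gamma|=0$.** These are exactly the components of $Z(\hat f_0)$ that avoid the active cubes and the sets $\pm\Omega_p$. They do not depend on $g$, so they contribute zero.

**Class 1: $|\gamma|>m_0$.** For an active cube $Q$ and dyadic $m>m_0$, let $X$ be the sum of $\theta(\gamma)/|\gamma|$ over the components of this class that meet $Q$ and have $m/2<|\gamma|\le m$. Then $|X|\lesssim1/m$, and $X$ is determined by an exploration of depth $\lesssim m$. Proposition 6 gives
$$|\mathbb E_g[XG]|\lesssim m^{-1/2}+\Delta^{-1}.$$
Sum over $Q$ and over the $\lesssim1$ dyadic values $m\le CR^2$. The contribution has modulus $\lesssim(m_0^{-1/2}+\Delta^{-1})\alpha T^2$.

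**Class 2: $1\le|\gamma|\le m_0$, and $\gamma$ meets a crowded cube.** Share $\theta(\gamma)$ equally among the crowded cubes that $\gamma$ meets. The total $X$ received by one cube is $\lesssim1$, and is determined by an exploration of depth $\lesssim m_0$. So $|\mathbb E_g[XG]|\lesssim m_0$. The contribution has modulus $\lesssim m_0\alpha^{3/2}T^2$.

**Class 3: $1\le|\gamma|\le m_0$, and $\gamma$ meets no crowded cube.** Share $\theta(\gamma)$ equally among the active cubes that $\gamma$ meets. Let $X\lesssim1$ be the total received by one cube. To compute $X$, modify the tracing: abandon a trace rather than open a cube that is crowded or uses a centre in $\pm S$. No component of this class is lost.

The queried space is now spanned by the ranges of $\lesssim m_0$ projections $\Pi_{p_i,L}$. After removing repetitions and antipodes, the $p_i$ are at $d_*$-distance at least $\Delta$ from each other and from $S$.

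Take an orthonormal basis of each range. By (2), the Gram matrix of their union differs from the identity by $\lesssim m_0\Delta^{-1/2}$ in norm. This is less than $1/2$ for small $\alpha$. For $x\in S$, (2) therefore gives
$$\|PK_x\|^2\le2\sum_i\|\Pi_{p_i,L}K_x\|^2\lesssim m_0/\Delta.$$
Proposition 6 yields $|\mathbb E_g[XG]|\lesssim m_0^{3/2}\Delta^{-1/2}$. The contribution has modulus $\lesssim m_0^{3/2}\Delta^{-1/2}\alpha T^2$.

Each of these bounds is $\lesssim\alpha^{1+1/200}T^2$, and so is $o(\alpha)T^2$. Together with Steps 1–4, this proves (12).

### Conclusion

By Lemma 9 and (12), we can fix $\alpha$ so small that $\mathbb E[N(D)G]\ge c\,\mathbb E|S|$ for all $n\ge T\ge T_0:=R^2$. Since $\mathbb EG=0$, Cauchy–Schwarz and (11) give
$$\operatorname{Var}N(D)\ge\frac{(\mathbb E[N(D)G])^2}{\mathbb EG^2}\ge c\,\mathbb E|S|\ge c\alpha T^2.$$
This proves both statements on the sphere.

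For the plane wave, fix $T\ge T_0$ and let $n\to\infty$. Almost surely the zero set of the plane wave is regular and transversal to the circle of radius $T$. So $N(B(o,T))$ converges in law to the number of its nodal loops in the disc. This equals the number of nodal domains contained in the disc, since each loop is the outer boundary of exactly one such domain. The counts are bounded by $CT^2$, so the variances converge. ∎
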